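\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\ft}{\mathfrak t}
\newcommand{\oC}{\mathbb C}
\newcommand{\oR}{\mathbb R}
\newcommand{\oZ}{\mathbb Z}
\newcommand{\oP}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sM}{\mathcal M}
\newcommand{\av}{\mathrm{av}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}

\title{A Torelli Theorem for QALF Hyperk\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a complete hyperk\"ahler manifold of any dimension, which in a generic region is asymptotic to a Gibbons--Hawking metric modulo a reflection group, is determined by its leading asymptotics and a finite weighted arrangement of affine subspaces. In particular, the monopole metrics and the Taub-NUT deformations of noncommutative instanton metrics are the only complete hyperk\"ahler metrics with their asymptotics.
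\end{abstract}

Moduli spaces of Euclidean monopoles and the bow varieties of Cherkis \cite{Ch} are higher-dimensional relatives of ALF gravitational instantons. Where the $n$ constituents of a configuration are far apart, the metric should be close to a $T^n$-invariant one, divided by a Weyl group. For monopoles this was predicted in \cite{GM,LWY} and proved by Bielawski \cite{B1,B2}. Bielawski, Borchard and Cherkis \cite{BBC} found the asymptotic metric of the Taub-NUT deformations of moduli spaces of noncommutative instantons. Here we prove the converse: \emph{the asymptotic metric determines the manifold}. More generally, we attach a finite arrangement of affine subspaces to every complete hyperk\"ahler manifold with leading asymptotics of this kind, and we show that it is a complete invariant (Theorem~\ref{main}). No symmetry or curvature bound is assumed, and nothing is assumed about the regions where constituents collide.

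In dimension four this is due to Minerbe \cite{Mi} and to Chen and Chen \cite{CC1,CC2}; see also \cite{BM}. In higher dimensions it was known for manifolds with an exact tri-Hamiltonian $T^n$-action \cite{B3}. For conical asymptotics there is Kronheimer's theorem \cite{Kr}, which Kotani \cite{Ko} has extended to algebraic metrics on resolutions of hyperk\"ahler quotients. Bielawski and Foscolo \cite{BF} expect all complete ``quasi-ALF'' hyperk\"ahler manifolds to come from Weyl-invariant hypertoric varieties. With the definition given below, our theorem is the uniqueness part of this picture; we do not address existence. It also shows that one-loop asymptotics and completeness suffice to identify a smooth Coulomb branch with a monopole moduli space, as proposed in \cite{SW,CH}.

As in \cite{Mi,CC1}, we begin by constructing sections of $\sO(2k)$ on the twistor space from harmonic functions. Their Hamiltonian flows are then compared with those of the model by Cook's method from scattering theory \cite{RS}. The scattering matrices turn out to be rational, and their divisors form the arrangement. The principle that only generic points of the hyperplanes matter comes from the theory of Coulomb branches \cite{BDG,BFN,BF}.

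\section{Gibbons--Hawking metrics, arrangements, and QALF manifolds}

Let $\ft$ be an $n$-dimensional Euclidean space, $\Lambda\subset\ft$ a lattice, and $W$ a finite, possibly trivial, group generated by reflections which preserve $\Lambda$. We write $T=\ft/2\pi\Lambda$ multiplicatively, as $\exp(i\ft)\subset T_\oC$. Cocharacters and characters are written $a\mapsto a^u$ and $\xi\mapsto\xi^\chi$, where $u\in\Lambda$ and $\chi\in\Lambda^*\subset\ft$.

Fix a nonempty finite set $U\subset\Lambda$ of pairwise non-proportional primitive vectors. We require the set of \emph{walls} $u^\perp$, $u\in U$, to be $W$-invariant and to contain all \emph{mirrors}, i.e., reflection hyperplanes of $W$. The walls cut $\ft$ into open \emph{chambers}. For $x=(x_1,x_2,x_3)\in\ft\otimes\oR^3$ put
\[
R=\min_{u\in U}|u\cdot x|,\qquad \rho=1+|x|.
\]
An \emph{arrangement} is a finitely supported, $W$-invariant assignment of integer weights $m_{u,c}$ to the flats $\{u\cdot x=c\}$, $u\in U$, $c\in\oR^3$. It defines the matrix
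\[
\Phi=1+\sum_{u,c}\frac{m_{u,c}}{2|u\cdot x-c|}\,uu^{\rm T}.
\]
For large $R_0$, the simply connected set $\{R>R_0\}$ carries a principal $T$-bundle with a connection $\theta$, such that $\omega_1^0=dx_1^{\rm T}\wedge\theta+dx_2^{\rm T}\wedge\Phi\,dx_3$ and its cyclic permutations are closed. These are the K\"ahler forms of the Gibbons--Hawking metric $\sum dx_i^{\rm T}\Phi\,dx_i+\theta^{\rm T}\Phi^{-1}\theta$. A \emph{model} is such a bundle $N$, for an arrangement supported at $c=0$, together with an extension of the action of $T$ to an action of $T\rtimes W$ which covers the linear action on $x$ and preserves the $\omega^0_i$. We write $m_u$ for the weights of the model; they may be zero.

\begin{Definition}\label{def}
A \emph{QALF manifold with model $N$} is a complete connected hyperk\"ahler manifold $(M,\omega_1,\omega_2,\omega_3)$ with a map $\iota\colon N\to M$, which induces an open embedding of $N/W$ and satisfies, for some $\tau>1$,
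\[
\bigl|\nabla^j(\iota^*\omega_i-\omega_i^0)\bigr|=O(R^{-\tau-j}),\qquad j\geq0.
\]
\end{Definition}

For $n=1$ this is the ALF condition. For $n>1$ the complement of $\iota(N)$ is noncompact.

\begin{Theorem}\label{main}
Every QALF manifold $M$ with model $N$ determines an arrangement $(m_{u,c})$ with $\sum_cm_{u,c}=m_u$, so that the following hold.
\begin{enumerate}
\item[$(i)$] Two QALF manifolds with the same model and the same arrangement are isomorphic as hyperk\"ahler manifolds.
\item[$(ii)$] If $m_{u,c}<0$, then $c=0$ and $u^\perp$ is a mirror. In this case either $m_{u,0}=-2$, or $m_{u,0}=-4$ and $\Lambda=\oZ u\oplus(\Lambda\cap u^\perp)$.
\item[$(iii)$] If $M$ is asymptotic, up to $O(R^{-\infty})$ with all derivatives, to the Gibbons--Hawking triple of some arrangement, then this is the arrangement of $M$.
\end{enumerate}
\end{Theorem}

The proof occupies Sections \ref{spectral}--\ref{proof}. We assume that $\tau<2$, and we increase $R_0$ whenever convenient. The letters $K$ and $\epsilon$ denote large and small positive constants, which may change from line to line.

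\subsection{The twistor space of the model}\label{model}

The twistor space \cite{HKLR} of $M$ is $Z=M\times\oP^1$, with real structure $\zeta\mapsto-1/\bar\zeta$ and with the fibrewise symplectic form $\omega(\zeta)=(\omega_2+i\omega_3)+2\omega_1\zeta-(\omega_2-i\omega_3)\zeta^2$. Similarly,
\[
\eta=(x_2+ix_3)+2x_1\zeta-(x_2-ix_3)\zeta^2
\]
maps the twistor space of $N$ to the total space $E$ of $\ft\otimes\sO(2)$, and each $c\in\oR^3$ gives a real section $c(\zeta)$ of $\sO(2)$. Let $h\in\ft$ be the component of $x$ in the direction of $\oR^3$ which corresponds to $\zeta$. All our hypotheses are invariant under rotations. We therefore state estimates at $\zeta=0$, where $h=x_1$; they hold uniformly in $\zeta$.

The bundle $N$ is the sum of a trivial bundle, with angle $\phi$, and of the bundles induced by the cocharacters $m_uu$ from the Hopf bundles
\[
\bigl\{(A_u,B_u)\in\oC^2;\ (A_u-\bar B_u\zeta)(B_u+\bar A_u\zeta)=u\cdot\eta\bigr\}.
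\]
For a chamber $C$ put
\begin{equation}\label{xi}
\xi_C=e^{x_1+i\phi-(x_2-ix_3)\zeta}\prod_{u>0\text{ on }C}(A_u-\bar B_u\zeta)^{m_uu}\prod_{u<0\text{ on }C}(B_u+\bar A_u\zeta)^{-m_uu}.
\end{equation}
This is the fibre coordinate of a holomorphic principal $T_\oC$-bundle $Y_C\to E$, and $\omega^0(\zeta)=-i\,d\eta^{\rm T}\wedge d\log\xi_C$. Where $h$ is within a bounded distance of $C$ and $R$ is large, the map $j_C=(\eta,\xi_C)$ to $Y_C$ is holomorphic, and $(\eta,\log\xi_C)$ are uniformly bi-Lipschitz local coordinates on $N$. Moreover,
\begin{equation}\label{logxi}
\log|\xi_C|=x_1+O(\log\rho),\qquad \partial\log|\xi_C|/\partial x_1=\Phi .
\end{equation}
In particular, $(\eta,\xi)$ is a value of $j_C$ whenever $\log|\xi|$ lies in $C$ and its distance from the walls exceeds $K\log\bigl(2+|\eta|+\bigl|\log|\xi|\bigr|\bigr)$.

The real structure maps $Y_C$ to $Y_{-C}$. An element $w\in W$ maps $Y_C$ to $Y_{wC}$ by $\xi\mapsto b\,w(\xi)$, with a constant $b\in T$. If $C$, $C'$ are adjacent along $u^\perp$ and $u>0$ on $C$, then $\xi_C=(u\cdot\eta)^{m_uu}\xi_{C'}$.

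\subsection{Averaging}

If $x_1\in\bar C$ and $v\in C$ is fixed, then
\begin{equation}\label{ray}
R(x_1+tv,x_2,x_3)\gtrsim R(x)+t,\qquad t\geq0 .
\end{equation}
Since the flats have codimension three, two points with $R\gtrsim L$, at distance $O(L)$ from each other, can be joined by a path of length $O(L)$ on which $R\gtrsim L$.

Call a tensor on $N$ \emph{negligible} if there is a $K$ such that it is $O(\rho^KR^{-j})$, with all derivatives, for every $j$. Let $X_v$, $v\in\ft$, generate the action of $T$; then $\nabla^jX_v=O(R^{-j})$. If a tensor $f$ satisfies $\nabla^jf=O(\rho^KR^{-j})$ for all $j$, then each Lie derivative along an $X_v$ gains a factor $R^{-1}$. Repeated integration along the orbits shows that $f$ differs from its $T$-average $f^\av$ by a negligible tensor.

This applies to $\omega_i$. The functions $\omega_i^\av(X_v,X_{v'})$ are constant and tend to zero, so they vanish. Hence $\omega_i^\av(X_v,\cdot)=-d(v\cdot x_i^\av)$, where $x^\av$ is a function of $x$ with $d(x^\av-x)=O(R^{-\tau})$. The limits of $x^\av-x$ along all rays \eqref{ray} exist and coincide, and we normalise them to be zero. Let $\mu$ be formed from $x^\av$ as $\eta$ is formed from $x$. Then $\mu$ is $W$-equivariant,
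\begin{equation}\label{mu}
\mu=\eta+O(R^{1-\tau}),\quad\text{and}\quad \omega(\zeta)(X_v,\cdot)+d(v\cdot\mu)\ \text{ is negligible.}
\end{equation}

\section{Spectral curves}\label{spectral}

Since $M$ is complete and Ricci-flat, we have volume doubling, the scale-invariant Poincar\'e inequalities on balls \cite{Bu}, the mean value inequality for nonnegative subharmonic functions \cite{LS}, and the gradient estimate for harmonic functions \cite{CY}. These will replace all information about the complement of $M^\circ=\iota(N)$.

\subsection{Large scale geometry}

\begin{Lemma}\label{coarse}
Every point of $M$ lies within a bounded distance of $M^\circ$. The map $x\colon M^\circ\to\oR^{3n}/W$ is a quasi-isometry for the distance of $M$. The map $\pi_1(M^\circ)\to\pi_1(M)$ is surjective.
\end{Lemma}

\begin{proof}
Let $L\gg1$. By \eqref{ray}, for every $p\in M^\circ$ the ball $B(p,L/8)$ contains a ball $B_p\subset M^\circ$ of radius $\epsilon L$ and volume $\asymp L^{3n}$, on which $R>3R_0$ and $|x-x(p)|<L/4$. By doubling, $\vol B(p,L)\asymp L^{3n}$, and only a bounded number of the balls $B_{p'}$, $p'\in B(p,L)\cap M^\circ$, can be pairwise disjoint. Hence $x(B(p,L)\cap M^\circ)$ is covered by a bounded number of balls of radius $L$. It therefore misses a sphere $|x-x(p)|=L'$ with $L\leq L'\leq KL$.

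Let $\vartheta(R)$ be a cut-off function, equal to $0$ for $R\leq2R_0$ and to $1$ for $R\geq3R_0$. Define $f$ on $B(p,L)$ to be $\vartheta(R)$ on $M^\circ\cap\{|x-x(p)|<L'\}$ and zero elsewhere. It is locally Lipschitz, and $\int|df|\lesssim L^{3n-3}$. By the Poincar\'e inequality, its $L^1$-distance from its mean is $O(L^{3n-2})$. Since $f=1$ on $B_p$, the zero set of $f$ has volume $O(L^{3n-2})$. By doubling, this set contains no ball of radius $\epsilon L$.

It follows that no point of $M$ is at distance $L/4$ from $M^\circ$. It also follows that $|x(p')-x(p)|\lesssim L$ for $p'\in B(p,L/2)\cap M^\circ$, since $f$ cannot vanish on all of $B_{p'}$. The opposite inequality between the two distances is given by the paths described at \eqref{ray}.

Finally, $\iota$ lifts to the covering of $M$ which corresponds to the image of $\pi_1(M^\circ)$. This covering is QALF, so it lies within a bounded distance of the lifted copy of $M^\circ$. A second preimage of a point $p\in M^\circ$ with $R(p)\gg1$ would be at distance $\gtrsim R(p)$ from this copy. Hence the covering is trivial.
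\end{proof}

We extend $x$, $R$, $\rho$ measurably to $M$, using nearby points of $M^\circ$. For $1\leq\epsilon L\leq L$ we obtain
\begin{equation}\label{vol}
\vol B(p,L)\asymp L^{3n},\qquad \vol\bigl(B(p,L)\cap\{R\leq\epsilon L\}\bigr)\lesssim\epsilon^3L^{3n}.
\end{equation}

\begin{Lemma}\label{thin}
For every $k$ there are $K$, $\epsilon$ such that a subharmonic function $0\leq f=O(\rho^k)$ on $M$ satisfies, for all $p\in M$ and $L\geq1/\epsilon$,
\[
f(p)\leq K\sum_{j\geq0}2^{-(k+1)j}\sup\bigl\{f(p');\ p'\in B(p,2^{j+1}L),\ R(p')\geq\epsilon2^jL\bigr\}.
\]
In particular, a harmonic function of polynomial growth, which is negligible on $N$, vanishes.
\end{Lemma}

\begin{proof}
The mean value inequality and \eqref{vol} give
\[
\sup_{B(p,L)}f\leq K\epsilon^3\sup_{B(p,2L)}f+K\sup_{B(p,2L)\cap\{R\geq\epsilon L\}}f .
\]
Choose $K\epsilon^3\leq2^{-k-1}$ and iterate. For the last statement let $L\to\infty$.
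\end{proof}

\subsection{Holomorphic functions of polynomial growth}

\begin{Proposition}\label{functions}
Let $P$ be a $W$-invariant homogeneous polynomial of degree $k$ on $\ft_\oC$. There is a unique holomorphic section $\hat P$ of $\sO(2k)$ on $Z$, of polynomial growth, such that $\hat P-P(\mu)$ is negligible. These sections Poisson commute and define a real holomorphic map $\Pi\colon Z\to E/W$.
\end{Proposition}

Thus each point of $M$ has a spectral curve, namely the image of its twistor line under $\Pi$.

\begin{proof}
We first work at $\zeta=0$. Let $\mathcal P$ be the space of invariant polynomials of degree at most $k$ on $\ft_\oC$, and $\mathcal H\supset\mathcal P$ the space of invariant complex harmonic polynomials of degree at most $k$ on $\oR^{3n}$. We may assume that $k\geq1$.

\emph{Step 1: asymptotic polynomials.} Let $f=O(\rho^{k+1/2})$ be holomorphic on $M$. On $N$ the $j$-th derivative of the curvature is $O(R^{-2-j})$, so interior estimates give $\nabla^jf=O(\rho^{k+1}R^{-j})$. Hence $f-f^\av$ is negligible. Up to negligible terms, $df^\av$ and $d\mu$ are of type $(1,0)$ and annihilate the $X_v$. Consequently, if we view $f^\av$ as a function of $(x_1^\av,\mu)$, its derivatives with respect to $x_1^\av$ and $\bar\mu$ are negligible.

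It follows that $f^\av$ has a limit $P_C(\mu)$ as $x_1^\av\to\infty$ along rays in a chamber $C$, and that $f-P_C(\mu)$ is negligible for $x_1^\av\in\bar C$. The function $P_C$ is entire and $O(|\mu|^{k+1/2})$, so it is a polynomial. Taking $x_1^\av=0$, we see that $P_C-P_{C'}$ tends to zero along generic rays. Thus $P_C$ is independent of $C$, and so it belongs to $\mathcal P$. By Lemma~\ref{thin}, the map $f\mapsto P_C$ is injective. We shall prove that it is surjective by counting dimensions, using a three circles argument as in \cite{Di,Xu}.

\emph{Step 2: three circles.} Consider functions or $1$-forms $\beta$ with $\nabla^*\nabla\beta=0$, and put $\|\beta\|_L^2=L^{-3n}\int_{\rho<L}|\beta|^2$. Suppose that $L_j\to\infty$ and that $\|\beta_j\|_{aL_j}$ is bounded. By the mean value inequality, the $\beta_j$ are uniformly bounded on $\{\rho<a'L_j\}$ for $a'<a$. Write them in the coframe $(dx,\theta)$, whose first two covariant derivatives are $O(R^{-2})$ and $O(R^{-3})$, and rescale $x$ by $L_j$. By interior estimates, a subsequence converges in $C^1$ away from the flats to a $T$-invariant, $W$-equivariant limit with harmonic components. The limit is locally bounded, so it is harmonic across the flats. By \eqref{vol}, the norms $\|\beta_j\|_{a'L_j}$ converge to the corresponding norms of the limit.

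In the limit $\|\beta\|_a^2=\sum_{l\geq0}b_la^{2l}$ with $b_l\geq0$. For $\gamma\notin\oZ$ and $\beta\neq0$ this gives $4^{-\gamma}\|\beta\|_2^2+4^\gamma\|\beta\|_{1/2}^2>2\|\beta\|_1^2$. Arguing by contradiction, we find $L_0(\gamma)$ such that, for $L\geq L_0$,
\begin{equation}\label{three}
\|\beta\|_{2L}\leq2^\gamma\|\beta\|_L\quad\Longrightarrow\quad\|\beta\|_L\leq2^\gamma\|\beta\|_{L/2}.
\end{equation}

\emph{Step 3: harmonic functions.} For $Q\in\mathcal H$ put $Q_L=\vartheta(R)Q(x/L)$. Let $B$ be a ball of radius $\asymp L$ containing $\{\rho<3L\}$, and $f_L$ the harmonic function on $B$ with the boundary values of $Q_L$. We have $\Delta(Q(x/L))=O(L^{-2}R^{-1}+L^{-1}R^{-2})$, and $d\vartheta$ is supported on a subset of $B$ of volume $O(L^{3n-3})$. The Dirichlet Poincar\'e inequality $\|\varphi\|_{L^2}\lesssim L\|d\varphi\|_{L^2}$ gives
\[
\Bigl|\int_B\langle dQ_L,d\varphi\rangle\Bigr|\lesssim L^{(3n-3)/2}\|d\varphi\|_{L^2},\qquad\varphi\in H_0^1(B),
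\]
and therefore $\|f_L-Q_L\|_{2L}=O(L^{-1/2})$. Thus, for $\gamma=k+1/4$ and large $L=2^jL_0$, the $f_L$ form a space of dimension $\dim\mathcal H$, all of whose elements satisfy the hypothesis of \eqref{three}. They then satisfy it at all smaller scales $2^{j'}L_0$. Choose bases orthonormal for $\|\cdot\|_{L_0}$ and let $j\to\infty$. We obtain a space $\hat{\mathcal H}$ of harmonic functions on $M$, of growth $O(\rho^{k+1/4})$ and of dimension $\dim\mathcal H$.

\emph{Step 4: holomorphic functions.} A form $\beta\in\bar\partial\hat{\mathcal H}$ satisfies $\nabla^*\nabla\beta=0$, $\bar\partial\beta=0$, $\bar\partial^*\beta=0$, and $\beta=O(\rho^{k-3/4})$. Take $\gamma=k-1/2$. The conclusion of \eqref{three} holds for all $L\geq L_0$, since otherwise it would fail at every scale $2^jL$, contradicting the growth of $\beta$. Hence bases of $\bar\partial\hat{\mathcal H}$, orthonormal for $\|\cdot\|_{L_j}$, subconverge to orthonormal systems of $(0,1)$-forms on the flat space $\oR^{3n}\times T$. These forms are invariant under $T$ and $W$, polynomial of degree at most $k-1$, and annihilated by $\bar\partial$ and $\bar\partial^*$.

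On $T$-invariant forms, $\bar\partial$ is the de Rham differential in the variables $(x_1,\bar\eta)$. By the polynomial Poincar\'e lemma, the limits belong to $\bar\partial\mathcal H$, which has dimension $\dim\mathcal H-\dim\mathcal P$. The kernel of $\bar\partial$ on $\hat{\mathcal H}$ therefore has dimension at least $\dim\mathcal P$. The map of Step~1 is thus bijective.

\emph{Step 5.} We now have $\hat P$ for each $\zeta$. Since $P(\mu)$ is a polynomial of degree $2k$ in $\zeta$, so is $\hat P$, by interpolation and the last statement of Lemma~\ref{thin}. Hence $\hat P$ is holomorphic on $Z$. The same statement shows that $P\mapsto\hat P$ is a ring homomorphism compatible with the real structures. It also shows that the Poisson brackets vanish, since they are negligible by \eqref{mu}.
\end{proof}

\subsection{Hamiltonian flows}

Let $\Sigma\subset E$ be the union of the complexified mirrors, and put $\delta(e)=\min\{1/2,\dist(e,\Sigma)\}$. The space
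\[
\tilde Z=\{(z,e)\in Z\times(E\setminus\Sigma);\ \Pi(z)=We\}
\]
is a $W$-covering of a dense open subset of $Z$. Let $\hat\eta\colon\tilde Z\to E$ be the second projection. For $v\in\ft_\oC$ define a real vector field $H_v$ along the fibres over $\oP^1$ by $\omega(\zeta)(H_v,\cdot)=i\,d(v\cdot\hat\eta)$. These vector fields are holomorphic and commute. Their analogues $H_v^0$ on the model satisfy $H_v^0\eta=0$ and $H_v^0\log\xi_C=v$.

\begin{Lemma}\label{flows}
The $H_v$ integrate to an action $z\mapsto v*z$ of $\ft_\oC$ on $\tilde Z$. If $z$ lies over a fixed compact subset of $Z$, then
\begin{equation}\label{speed}
\rho(v*z)\lesssim\bigl(1+\delta(\hat\eta)^{-K}|v|\bigr)^{4/3}.
\end{equation}
If $\hat\eta$ is near a point which lies on a single mirror $u^\perp$, and $v\in u^\perp$, then $\delta^{-K}$ can be omitted.
\end{Lemma}

\begin{proof}
Let $P$ be homogeneous of degree $k$ and let $\kappa>0$ be small. Apply Lemma~\ref{thin} to $|\hat P-P(\eta(p))|$ with $L=\rho(p)^\kappa/\epsilon$. Negligible terms are bounded on the sets occurring there, and so
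\[
|\hat P(p)-P(\eta(p))|\lesssim L\,(|\eta(p)|+L)^{k-1}.
\]
Suppose that $\Pi(p)$ lies in a compact set. The basic invariants have no common zero except the origin, so $|\eta(p)|\lesssim L$. The same inequality now gives $|\hat P|\lesssim L^k$ on $B(p,1)$. By the gradient estimate, $|d\hat P|\lesssim\rho^{1/4}$ at $p$.

Since $v\cdot\hat\eta$ is locally a function of the $\hat P$ with derivative $O(\delta^{-K}|v|)$, we get $|H_v|\lesssim\delta^{-K}|v|\rho^{1/4}$. In the last case of the statement, this function is holomorphic across the mirror. As $\hat\eta$ is conserved, the claims follow from Lemma~\ref{coarse}.
\end{proof}

\section{Scattering matrices}

\subsection{Wave operators}

Fix $\kappa\in(0,1)$. For $p\in N$ and $e\in E$ consider the condition
\begin{equation}\label{remote}
R(p)\geq\bigl(\rho(p)/\delta(e)\bigr)^\kappa,\qquad R(p)\gg1 .
\end{equation}
The lower bound on $R$, and all constants below, may depend on $\kappa$. Suppose that \eqref{remote} holds with $e=\mu(p)$. Then negligible terms are $O(R^{-\infty})$ near $p$. The local inverse of $E\to E/W$ at $e$ has radius of definition and derivatives controlled by powers of $\rho/\delta$. Hence $\Pi(\iota p)$ has a unique representative within $O(R^{-\infty})$ of $\mu(p)$. This defines a lift $\hat\iota(p)\in\tilde Z$ of $\iota(p)$. The map $\hat\iota$ is injective, because $|w\mu-\mu|\gtrsim\delta$ for $w\neq1$. On its domain $\hat\eta-\mu=O(R^{-\infty})$ with all derivatives, and \eqref{mu} gives
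\begin{equation}\label{H}
H_v=H_v^0+O(R^{-\tau}),\qquad\nabla H_v=O(R^{-2}).
\end{equation}

\begin{Proposition}\label{wave}
For each chamber $C$ there is an open holomorphic embedding $\Theta_C\colon Y_C|_{E\setminus\Sigma}\to\tilde Z$ over $E$, which is $\ft_\oC$-equivariant and fibrewise symplectic. These embeddings are compatible with $W$ and with the real structures. Let $Z_C$ be the image of $\Theta_C$ and $\hat\xi_C$ the fibre coordinate on it. If $h(p)$ is within a bounded distance of $C$, then:
\begin{enumerate}
\item[$(a)$] if \eqref{remote} holds with $e=\mu(p)$, then $\hat\iota(p)\in Z_C$ and $\log\hat\xi_C(\hat\iota p)=\log\xi_C(p)+O(R^{1-\tau})$;
\item[$(b)$] if \eqref{remote} holds with $e=\eta(p)$, then $\Theta_C(j_Cp)=\hat\iota(p')$, where $\dist(p,p')=O(R^{1-\tau})$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $v$ be the centre of mass of the intersection of $C$ with the unit ball. This choice is compatible with $W$ and with $C\mapsto-C$. Follow $H_v$ from a point as in $(a)$. As long as \eqref{remote} holds with exponent $\kappa/2$, we have $\dot x_1=v+O(1/R)$ and $\dot\eta=O(R^{-\tau})$. Thus $R(t)\gtrsim R(0)+t$ and $\rho(t)\lesssim\rho(0)+t$. Since $\hat\eta$ is conserved, the condition persists for all $t\geq0$.

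Let $Z_C$ be the set of points whose trajectory is eventually of this kind. It is open and $\ft_\oC$-invariant. By \eqref{H}, the limit
\[
\Omega(z)=\lim_{t\to\infty}e^{-tv}\,j_C\bigl(\hat\iota^{-1}(tv*z)\bigr)\in Y_C
\]
exists locally uniformly on $Z_C$. It covers $\hat\eta$, it is equivariant, and it satisfies the estimate in $(a)$.

Since $\nabla H_v$ is integrable along the trajectories, the fibrewise differential of the time $t$ flow and its inverse are bounded, while its derivative in $\zeta$ is $O(t)$. For the complex structure of $Z$, the form $\bar\partial j_C$ has no $d\bar\zeta$-component and is $O(R^{-\tau})$. Hence $\bar\partial$ of the expression under the limit is $O(t^{1-\tau})$, and $\Omega$ is holomorphic. By elliptic estimates, $\Omega\circ\hat\iota$ and $j_C$ become $C^1$-close on the fibres along each trajectory. The difference between $\omega(\zeta)$ and the pull-back of the symplectic form of $Y_C$ is invariant under the flow and tends to zero along it. Therefore it vanishes.

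Given $y\in Y_C|_{E\setminus\Sigma}$, we have $e^{tv}y=j_C(p_t)$ for large $t$, by \eqref{logxi}. The $C^1$-estimate shows that $e^{tv}y$ has exactly one preimage under $\Omega\circ\hat\iota$ near $p_t$. The trajectory of any preimage of $y$ approaches $p_t$. Thus $\Omega$ is bijective, and we put $\Theta_C=\Omega^{-1}$.

For $(b)$, let $p_t$ be the trajectory of $H_v^0$ through $p$. For large $t$ we have $\Theta_C(j_Cp_t)=\hat\iota(p_t')$ with $\dist(p_t,p_t')<\epsilon$. As long as this holds, $(a)$ improves the bound to $O(R(p)^{1-\tau})$. By continuity it holds down to $t=0$.
\end{proof}

\subsection{An estimate near a mirror}

At a small distance $\delta$ from a mirror, Proposition~\ref{wave} requires $R\geq\delta^{-\kappa}$. In rational directions we need to replace this by a logarithmic condition.

\begin{Lemma}\label{log}
Let $\eta_0\in\ft_\oC$ lie on a single mirror $u^\perp$, and let $v\in C\cap\Lambda$. There is a $\ft_\oC$-valued function $\nu$ on an open subset of $M$ with the following property. If $\eta$ is close to $\eta_0$, $a=u\cdot\eta\neq0$, $\xi\in T$, and $t\geq K\log(1/|a|)$, then $\Theta_C(\eta,e^{tv}\xi)$ projects to a point of the domain of $\nu$ at which $|u\cdot\nu-a|<|a|/2$.
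\end{Lemma}

\begin{proof}
Write $x=(\ell,x^\perp)$, where $\ell$ is the Euclidean coordinate in the direction of $(v,0,0)$. Put
\[
\psi=|x^\perp|^2/\ell-\sqrt\ell,\qquad D=\{\ell>0,\ \psi<-K\}\subset N.
\]
On $D$ we have $|x^\perp|<\ell^{3/4}$ and $R\asymp\ell$, and $D$ embeds in $M$. The Euclidean Hessian of $\psi$ is $\gtrsim\ell^{-3/2}$, its gradient is bounded, and $\nabla dx=O(\ell^{-2})$. Hence $\psi$ and $\ell+\psi$ have complex Hessians $\gtrsim\ell^{-3/2}$. In particular, $\ell+\psi-\log(-K-\psi)$ is a strictly plurisubharmonic exhaustion of $D$.

The canonical bundle is flat and $\bar\partial\mu=O(\ell^{-\infty})$. H\"ormander's theorem \cite{Ho}, with the plurisubharmonic weight $-8\log(-\psi)$, gives a holomorphic $\nu$ on $D$ with $\int|\nu-\mu|^2\psi^8<\infty$. By interior estimates, $\nu-\mu=O(\ell^{-2})$, with derivatives, for $|x^\perp|\leq\sqrt\ell$. By \eqref{logxi}, this region contains a uniform neighbourhood of the tube
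\[
\mathcal T=\bigl\{|\eta-\eta_0|<1,\ \bigl|\log|\xi_C|-tv\bigr|<1\text{ for some }t\gg1\bigr\}.
\]

For an invariant polynomial $P$, the holomorphic function $f=\hat P-P(\nu)$ tends to zero along $\mathcal T$. Let $\eta$ vary in a small ball away from $\Sigma$, and $\xi$ near $T$. The function $\lambda\mapsto f(\Theta_C(\eta,e^{\lambda v}\xi))$ is $2\pi i$-periodic on a right half-plane and tends to zero. By the Schwarz lemma it is $O(|e^{-\lambda}|)$. Thus $f=O(e^{-t})$ on a ball of fixed radius at each height $t$ of the tube. The geometry is bounded there, so the three balls inequality for harmonic functions gives $f=O(e^{-4\epsilon t})$ in $C^1$ on all of $\mathcal T$.

Consequently, at points of $\mathcal T$ where $\nu$ is near $\eta_0$ and $|u\cdot\nu|\geq e^{-\epsilon t}$, the branch of $\hat\eta$ nearest to $\nu$ equals $\nu+O(e^{-2\epsilon t})$ in $C^1$. On this branch $H_v\log\xi_C=v+O(t^{-\tau})$. Now follow the trajectory $\Theta_C(\eta,e^{tv}\xi)$ backwards from $t=\infty$. As long as it stays in $\mathcal T$ and on this branch, and $|a|\geq2e^{-\epsilon t}$, we have $\log|\xi_C|=tv+O(t^{1-\tau})$ and $\nu=\eta+O(e^{-2\epsilon t})$ along it. Hence it can leave neither the tube nor the branch while $|a|\geq2e^{-\epsilon t}$.
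\end{proof}

\subsection{The arrangement}

\begin{Proposition}\label{scatter}
There is a unique arrangement $(m_{u,c})$ such that, whenever $C$, $C'$ are adjacent along $u^\perp$ with $u>0$ on $C$,
\begin{equation}\label{S}
\Theta_{C'}(\eta,\xi)=\Theta_C\bigl(\eta,F_u^{\,u}\,\xi\bigr),\qquad F_u=\prod_c\bigl(u\cdot\eta-c(\zeta)\bigr)^{m_{u,c}},
\end{equation}
away from the zeros of $F_u$. It satisfies $\sum_cm_{u,c}=m_u$, and $m_{u,c}\geq0$ unless $c=0$ and $u^\perp$ is a mirror.
\end{Proposition}

\begin{proof}
Put $a=u\cdot\eta$. Choose $v_0\in\Lambda$ in the common wall, so that $v_0+u\in C$ and $v_0-u\in C'$. The set $Z_C\cap Z_{C'}$ is a union of orbits, lying over an open set $O\subset E\setminus\Sigma$. The ratio $S=\hat\xi_C/\hat\xi_{C'}$ is a holomorphic map $O\to T_\oC$.

\emph{Step 1: large $a$.} Fix any $J\geq1$, and let $|a|\gg1$, $|\eta|\lesssim|a|^J$, $\delta(\eta)\gtrsim|a|^{-J}$. Apply Proposition~\ref{wave}, for both chambers, at a point over $\eta$ with $h=|a|v_0$. We find that $\eta\in O$ and
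\begin{equation}\label{sigma}
\sigma:=\log\bigl(S\,a^{-m_uu}\bigr)=O(|a|^{1-\tau}).
\end{equation}
Let $\eta_0\notin\Sigma$ with $u\cdot\eta_0=1$, and let $b\in u^\perp$. Consider $\lambda\mapsto\sigma(t\eta_0+\lambda b)$ on the disc $|\lambda|\leq|t|^J$, with discs of radius $|t|^{-J}$ about the points of $\Sigma$ removed. These points are at distance $\asymp|t|$ from $\lambda=0$. Cauchy's formula gives $\partial_b\sigma(t\eta_0)=O(|t|^{-J})$. This holds for every $J$, and the left-hand side is holomorphic in $t$ near $\infty$. Hence it vanishes.

Thus $\sigma$ depends only on $a$ and $\zeta$, on an open cone. Since $\Theta_C$ and $\Theta_{C'}$ are symplectic, $d\eta^{\rm T}\wedge d\sigma=0$, and so $\sigma$ is a multiple of $u$. Therefore $S=F^u$, where
\[
F=a^{m_u}\Bigl(1+\sum_{j\geq1}f_j(\zeta)a^{-j}\Bigr),\qquad f_j\in H^0(\oP^1,\sO(2j)),
\]
converges for $|a|>K$. By analytic continuation of the identity $\Theta_{C'}(\eta,\xi)=\Theta_C(\eta,F^u\xi)$, this holds on all of $\{|a|>K\}\setminus\Sigma$.

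\emph{Step 2: rationality.} Fix $\zeta$ and a line $\eta=\eta_\parallel+au/|u|^2$, where $\eta_\parallel\in u^\perp$ is generic and large. The disc $|a|\leq2K$ on this line meets $\Sigma$ at most at $a=0$. Let $\Delta$ be the open disc with the point of $\Sigma$, if any, removed. Let $O'$ be the component of $O\cap\Delta$ which contains the annulus $K<|a|<2K$. On $O'$ we have $S=F^u$, with $F$ holomorphic and nonzero.

Suppose that $|F(a)|=e^{2t}$, with $t$ large. Then, for some $\xi\in T$,
\begin{equation}\label{overlap}
\Theta_{C'}\bigl(\eta,e^{t(v_0-u)}\bigr)=\Theta_C\bigl(\eta,e^{t(v_0+u)}\xi\bigr).
\end{equation}
If $a$ lies in a compact subset of $\Delta$, then Proposition~\ref{wave}$(b)$ shows that the two sides are images under $\hat\iota$ of points with $h\in C'$ and $h\in C$, respectively. This contradicts the injectivity of $\hat\iota$. Hence $F$ is bounded on the intersection of $O'$ with any compact subset of $\Delta$.

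If $F$ had a nonzero limiting value at a point of $\Delta\cap\partial O'$, this point would belong to $O$, by continuity of $\Theta_C$ and $\Theta_{C'}$. Thus $F$ tends to zero there. By Rad\'o's theorem, its extension by zero is holomorphic on $\Delta$.

Now let $u^\perp$ be the mirror of $s\in W$, so that $C'=sC$. The left-hand side of \eqref{overlap} has the same image in $M$ as $\Theta_C(s\eta,e^{t(v_0+u)}\xi')$, for some $\xi'\in T$. If $t\geq K\log(1/|a|)$, Lemma~\ref{log} shows that $u\cdot\nu$ is within $|a|/2$ of both $a$ and $-a$ at this point, which is absurd. Hence $F$ has at most a pole at $a=0$.

Thus $F$ is rational for each $\zeta$, and so only finitely many $f_j$ are nonzero. It has no finite poles, except at $a=0$ in the case of a mirror.

The function $F$ does not depend on the pair $(C,C')$. Indeed, two such pairs lie on a closed gallery which crosses $u^\perp$ exactly twice. The product of the maps $S$ along the gallery is $1$, and we compare the parts of their divisors which are parallel to $u^\perp$. The compatibility of the $\Theta_C$ with $W$ and with the real structure now shows that the divisors form a $W$-invariant collection, and that $f_1$ is real.

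\emph{Step 3: the zeros are periods.} Near a generic $\zeta$, let $c_i(\zeta)$ be the distinct nonzero roots of $F$, with multiplicities $m_i$. On a generic line as above, lift a small disc about $c_i$ in two ways: by $\Theta_{C'}(\eta,1)$ and by $\Theta_C(\eta,1)$. Let $D_i$ be the difference of these two holomorphic discs; $\omega(\zeta)$ vanishes on both.

The boundary of $D_i$ lies in the surface $\{\Theta_C(\eta,\lambda^u)\}$ over our line, where it is homologous to $m_i$ times the circle $|\lambda|=1$. Hence $m_jD_i-m_iD_j$ can be completed to a $2$-cycle by a chain in this surface. On the surface $\omega(\zeta)=-i\,d(a\,d\log\lambda)$, and the integral of $a\,d\log F$ around $c_i$ is $2\pi i\,m_ic_i$. By Stokes' theorem, the period of $\omega(\zeta)$ over the cycle is $\pm2\pi m_im_j(c_i-c_j)$.

The class of the cycle in $H_2(M)$ is locally constant in $\zeta$. Therefore $c_i-c_j$ is a real section of $\sO(2)$. So is $\sum m_ic_i=-f_1$, and hence so is each $c_i$.
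\end{proof}

This is the arrangement of Theorem~\ref{main}. Let $E^\circ\subset E$ be the complement of $\Sigma$ and of the zeros of all $F_u$. Over $E^\circ$ the sets $Z_C$ coincide. Put $\delta_\circ(e)=\min\{1/2,\dist(e,E\setminus E^\circ)\}$.

\begin{Proposition}\label{onto}
We have $Z_C=\tilde Z$ over $E^\circ$. Over any compact subset of $Z$, $\bigl|\log|\hat\xi_C|\bigr|\leq\delta_\circ(\hat\eta)^{-K}$.
\end{Proposition}

\begin{proof}
Let $z\in Z_C$ lie over a compact subset of $Z$, and suppose that $\ell=\bigl|\log|\hat\xi_C(z)|\bigr|\geq K/\delta_\circ$. By \eqref{S}, the coordinates $\log|\hat\xi|$ for different chambers differ by $O(\log\ell)$. Choose $v\in\ft$ with $|v|\leq\sqrt\ell$, such that $\log|\hat\xi_C(z)|+v$ is at distance $\gtrsim\sqrt\ell$ from all walls. By \eqref{logxi} and Proposition~\ref{wave}$(b)$, $\rho(v*z)\gtrsim\ell$. Now \eqref{speed} gives $\ell\lesssim(\delta_\circ^{-K}\sqrt\ell)^{4/3}$, which is the required bound.

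It follows that $Z_C$ is closed in $\tilde Z$ over $E^\circ$. It is also open and $W$-invariant there. The set $\Pi^{-1}(E^\circ/W)$ is connected, being the complement of a proper analytic subset of $Z$. This proves the first claim.
\end{proof}

\section{Twistor lines near a node}\label{nodes}

We now know the twistor space away from the mirrors. Every twistor line meets them, however, and it is there that $M$ differs from a Gibbons--Hawking metric.

Call a unit vector $x'\in\ft\otimes\oR^3$ \emph{generic} if the vectors $u\cdot x'$ are nonzero and pairwise non-parallel, and no $u\cdot x'$ is parallel to a $c\neq0$ with $m_{u,c}\neq0$. The non-generic vectors have codimension at least two. We can therefore fix a nonempty, connected, $W$-invariant, relatively compact open set of generic vectors. Let $N^*\subset N$ be the set where $x=Lx'$, with $x'$ in this set and $L\gg1$. The symbol $o(1)$ refers to $L\to\infty$.

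\subsection{A double cover}

Let $p_0\in N^*$ and let $u^\perp$ be the mirror of $s\in W$. We call the two zeros of $u\cdot\eta(p_0,\zeta)$ \emph{nodes}. Rotate one of them to $\zeta=0$. Choose a chamber $C$ with $x_1(p_0)\in\bar C$, and change the sign of $u$, if necessary, so that $u\cdot x_1(p_0)>0$. Then $u\cdot x_1\asymp L$, and $|u'\cdot\eta|\asymp L$ for the other walls. For a small fixed $\epsilon$ put
\[
V=\bigl\{(p,\zeta);\ |x(p)-x(p_0)|<1,\ |u\cdot\eta(p,\zeta)|<\epsilon,\ \zeta\text{ near }0\bigr\}\subset Z .
\]
This set is foliated by the \emph{twistor discs} $p=\text{const}$, on which $\eta$ and $\xi_C$ are holomorphic and $u\cdot\eta$ is a coordinate. The \emph{collar} of $V$ is the part where $|u\cdot\eta|>\epsilon/3$.

In this section $a=u\cdot\hat\eta$, the projection of $\hat\eta$ to $u^\perp$ is $\hat\eta_\parallel$, and $\hat\xi=\hat\xi_C$. By Proposition~\ref{functions}, $\hat\eta_\parallel$ and $Q=a^2$ are holomorphic functions on $V$. They differ from $\eta_\parallel$ and $(u\cdot\eta)^2$ by $o(1)$, with fibrewise derivatives. Hence $Q$ has two zeros on each twistor disc. Every component of its divisor meets every disc. Thus \emph{either $Q$ is a square, or its divisor is reduced}.

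Let $\tilde V$ be the normalisation of the double cover $\{a^2=Q\}$, with involution $s$. By Proposition~\ref{onto}, $\hat\xi$ is defined on $\tilde V\setminus\{a=0\}$. We lift the collar to $\tilde V$ by $\hat\iota$. There, by Proposition~\ref{wave},
\begin{equation}\label{collar}
(\hat\eta,\log\hat\xi)=(\eta,\log\xi_C)+o(1).
\end{equation}
Put $q=-m_{u,0}$. Applying \eqref{S} along a minimal gallery from $C$ to $sC$, we obtain
\begin{equation}\label{reflect}
\hat\xi\circ s=a^{-qu}\,\beta(\hat\eta,\zeta)\,s(\hat\xi).
\end{equation}
Here $\beta$ is $T_\oC$-valued, holomorphic across $a=0$, and determined by the model and the arrangement. We have $\log|\beta|=O(\log L)$. Let $\psi\in\Lambda^*$ be orthogonal to $u$. Then $\beta^\psi$ involves only the $F_{u'}$ for the other walls, and $\beta^\psi\cdot(\beta^\psi\circ s)=1$. Consequently $\beta^\psi=\pm1+O(1/L)$.

\begin{Lemma}\label{mero}
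Near a generic point of $\{a=0\}\subset\tilde V$ there is an integer $j$, such that $a^{-ju}\hat\xi$ extends to a holomorphic map to $T_\oC$.
\end{Lemma}

\begin{proof}
We fix $L$ and let $a\to0$. Suppose that $\ell=\bigl|u\cdot\log|\hat\xi(z)|\bigr|\geq|a|^{-1/2}$. Choose $v\in u^\perp$ with $|v|\leq\sqrt\ell$, such that $\log|\hat\xi(z)|+v$ is at distance $\gtrsim\sqrt\ell$ from all walls. By Proposition~\ref{onto}, this vector has length at most $|a|^{-K}$. Hence Proposition~\ref{wave}$(b)$ applies, for a small $\kappa$, and gives $\rho(v*z)\gtrsim\ell$. On the other hand, the last statement of Lemma~\ref{flows} gives $\rho(v*z)\lesssim\ell^{2/3}$. This is impossible for small $a$.

The pluriharmonic function $u\cdot\log|\hat\xi|$ is therefore $O(|a|^{-1/2})$. At a generic point $a$ is a local coordinate, so $d(u\cdot\log\hat\xi)$ is the sum of a holomorphic form and a constant multiple of $da/a$.

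Since $Q$ is $C^2$-close to $(u\cdot\eta)^2$, it is nowhere locally constant on the level sets of the submersion $(\zeta,\hat\eta_\parallel)$. At a generic point of $\{a=0\}$, the functions $\zeta$, $\hat\eta_\parallel$, $a$ are thus part of a coordinate system. The fibrewise form $d\hat\eta^{\rm T}\wedge d\log\hat\xi=i\omega(\zeta)$ is holomorphic. Its coefficients of $d\hat\eta_\parallel\wedge da$ show that $\partial_a(\log\hat\xi)_\parallel$ is holomorphic. Hence $\log\hat\xi-ju\log a$ is holomorphic for some $j\in\oC$. Since $\hat\xi$ is single-valued and $u$ is primitive, $j\in\oZ$.
\end{proof}

\subsection{Coordinates across the mirror}

\begin{Proposition}\label{chart}
Either $q\leq0$, or $q=2$, or $q=4$ and $u/|u|^2\in\Lambda^*$. There is a holomorphic map $(\eta_*,\xi_*)\colon V\to\ft_\oC\times T_\oC$ with
\[
(\eta_*,\log\xi_*)=(\eta,\log\xi_C)+o(1).
\]
On the collar it is a function of $(\zeta,\hat\eta,\hat\xi)$, which depends only on the model, the arrangement and, if $q=4$, a sign.
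\end{Proposition}

\begin{proof}
By the maximum principle on the twistor discs, it is enough to check the estimate on the collar. Elliptic estimates then give it fibrewise in $C^1$, so that $(\zeta,\eta_*,\xi_*)$ is a chart on a slightly smaller set.

\emph{Case 1: $Q$ is a square.} Then $\tilde V$ consists of two copies of $V$, and we use the one which contains the collar. By \eqref{collar}, $\hat\xi$ has winding number zero on the boundary of a twistor disc. Thus $j=0$ in Lemma~\ref{mero}, and we take $(\eta_*,\xi_*)=(\hat\eta,\hat\xi)$.

We claim that $q\leq0$ in this case. Take $\zeta=0$, $\xi=\xi_C(p_0)$, and $\eta=\eta(p_0)+au/|u|^2$. The difference between $\log|a^{-qu}\beta\,s(\xi)|$ and $\log|\xi|$ is $-(q\log|a|+t)u+O(1/L)$, where $t\asymp L$ is positive and continuous in $a$. If $q>0$, the bracket vanishes for some exponentially small $a\neq0$. Then $(\eta,\xi)$ and $(s\eta,a^{-qu}\beta\,s(\xi))$ are the coordinates of two distinct points of $V$. By \eqref{reflect}, they are the same point of $Z$. This is a contradiction.

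\emph{Case 2: the divisor of $Q$ is reduced.} Now $\tilde V=\{a^2=Q\}$ is connected, and $s$ fixes $\{a=0\}$. By \eqref{reflect}, $j=-q/2$ along every component. Thus $q$ is even and, by normality, $G=a^{qu/2}\hat\xi$ is a holomorphic map $\tilde V\to T_\oC$. Also $\beta^\psi=1$ on $\{a=0\}$, for $\psi\perp u$.

Choose a basis $\chi,\psi_1,\dots,\psi_{n-1}$ of $\Lambda^*$ with $\chi\cdot u=1$ and $\psi_l\perp u$, and put
\[
\Gamma=\frac{G^\chi}{G^\chi\circ s}=(-1)^{q/2}a^q\,\beta^{-\chi}\,\hat\xi^{\,2u/|u|^2}.
\]
On the collar $|\Gamma|$ is exponentially large in $L$, and $\Gamma$ has winding number $q$. The function $(\Gamma-\Gamma^{-1})/a$ is holomorphic and $s$-invariant, so it descends to $V$. It has $q-1$ zeros on each twistor disc. Therefore $q>0$.

The two zeros of $Q$ on a twistor disc are distinct. Otherwise the disc would lift to $\tilde V$, whereas $G^\chi$ has no zeros and has winding number $q/2\neq0$. Hence the preimage of each disc is an annulus, on which $G^\chi$ has a $(q/2)$-th root $\gamma$, of winding number one. The quotient $y=\gamma/(\gamma\circ s)$ does not depend on the choice of the root. It is a holomorphic function on $\tilde V$, and $y^{q/2}=\Gamma$.

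Along the $T$-orbits in the collar, $\Gamma$ winds like the character $2u/|u|^2$. Hence $4u/(q|u|^2)\in\Lambda^*$. Pairing with $u$, we see that $q=2$, or $q=4$ and $u/|u|^2\in\Lambda^*$.

Since $|y|\gg1$ on the collar, the holomorphic function $(\gamma-\gamma\circ s)/a$ on a twistor disc has winding number zero. Thus it does not vanish. We define $(\eta_*,\xi_*)$ by $(\eta_*)_\parallel=\hat\eta_\parallel$ and
\begin{gather*}
u\cdot\eta_*=a\,\frac{y+1}{y-1}=\frac{\gamma+\gamma\circ s}{(\gamma-\gamma\circ s)/a},\qquad
\xi_*^\chi=\hat\xi^\chi\Bigl(1-\frac1y\Bigr)^{q/2}=\Bigl(\frac{\gamma-\gamma\circ s}{a}\Bigr)^{q/2},\\
\xi_*^{\psi_l}=\hat\xi^{\psi_l}\sqrt{\beta^{\psi_l}},
\end{gather*}
where the square root is close to $1$. All these functions are holomorphic and $s$-invariant, and the components of $\xi_*$ do not vanish. The estimate on the collar follows from \eqref{collar}. Finally, $y=\Gamma$ if $q=2$, while $y$ is one of the two square roots of $\Gamma$ if $q=4$.

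The two cases occur for $q\leq0$ and $q>0$, respectively. Thus the arrangement also determines which formula applies.
\end{proof}

\begin{Remark}
For $q>0$ the function $Q-(u\cdot\eta_*)^2$ is exponentially small but nowhere zero. This is the instanton correction. In dimension four, the weights $-4$ and $-2$ at the origin give the Atiyah--Hitchin manifold and its double cover \cite{AH}.
\end{Remark}

\section{The Torelli theorem}\label{proof}

Part $(ii)$ of Theorem~\ref{main} is contained in Propositions \ref{scatter} and~\ref{chart}.

\begin{proof}[Proof of Theorem~\ref{main}$(i)$]
Let $M$ and $M'$ have the same model and arrangement. By \eqref{S}, the maps $\Theta_C'\circ\Theta_C^{-1}$ agree on overlaps. They descend to a real, holomorphic, fibrewise symplectic map $\Psi$ from an open subset of $Z$ to $Z'$.

We first match the signs. For a mirror with $q=4$ take $\chi=u/|u|^2$, and consider $y/(y'\circ\Psi)=\pm1$ on the collar. A different choice of the chamber or of the rotation multiplies $y$ and $y'\circ\Psi$ by the same function. Since $N^*$ is connected, the ratio depends only on the signed vector $u$. It is $W$-invariant, and so it is the same for $u$ and $-u$.

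Let $b\in T$ be the product of the elements $(-1)^u$ over the mirrors for which the ratio is $-1$. Then $b$ is $W$-invariant. Two distinct mirrors with $q=4$ are orthogonal, since the square of the cosine of their angle is an integer. Thus $b^\chi$ is equal to the ratio, for each such mirror. Replacing $\iota'$ with $\iota'\circ b$ replaces $\Theta_C'$ with $\Theta_C'\circ b$. This changes neither the arrangement nor $y'$, and it multiplies $y'\circ\Psi$ by $b^\chi$. We may therefore assume that all the signs agree.

Let $p\in N^*$, and restrict $\Psi$ to the twistor line of $\iota(p)$. Where $|u\cdot\eta|>\epsilon/3$ for all mirrors, it is defined, and its values are within $o(1)$ of $\iota'(p)$, by Proposition~\ref{wave}. On each collar, $\Psi$ is the identity map in the charts of Proposition~\ref{chart}. It therefore extends holomorphically across the nodes, with the same estimate. We obtain a real holomorphic section of $Z'$. This is a map $\varphi\colon\oP^1\to M'$, invariant under the antipodal map, with image in a ball of radius $o(1)$ about $\iota'(p)$.

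We claim that $\varphi$ is constant. In normal coordinates on this ball, the complex structures of $M'$ differ from flat ones by $o(1)$. Hence $|\bar\partial_0\varphi|\leq o(1)|d\varphi|$, where $\bar\partial_0$ is the Cauchy--Riemann operator of the flat twistor space $\sO(1)^{\oplus2n}$. The real holomorphic sections of the latter are the constant maps. The elliptic estimate for $\bar\partial_0$ therefore gives $\|d\varphi\|_{L^2}\lesssim\|\bar\partial_0\varphi\|_{L^2}$, and $d\varphi=0$ for large $L$.

Thus $\Psi(\iota(p),\zeta)=(f(\iota(p)),\zeta)$ for a smooth map $f\colon\iota(N^*)\to M'$. Since $\Psi$ is symplectic, $f^*\omega'(\zeta)=\omega(\zeta)$ for an open set of $\zeta$. Hence $f^*\omega_i'=\omega_i$ for $i=1,2,3$, and $f$ is a local isometry.

The metrics are complete and real analytic, so a lift of $f$ extends to an isomorphism $\tilde f$ of the universal covers. The maps $f\circ\iota$ and $\iota'$ are close, and hence homotopic, on $N^*/W$. The set $N^*$ is connected and invariant under $T\rtimes W$, so $\pi_1(N^*/W)\to\pi_1(N/W)$ is surjective. By Lemma~\ref{coarse}, $\pi_1(N^*/W)$ maps onto both $\pi_1(M)$ and $\pi_1(M')$. Consequently, $\tilde f$ conjugates one group of deck transformations onto the other. It descends to an isomorphism $M\simeq M'$.
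\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}$(iii)$]
Let $N^1$ be the Gibbons--Hawking space of an arrangement with total weights $m_u$. It has coordinates $\xi_C^1$ as in \eqref{xi}, with one Hopf bundle for each flat. Their transition functions $F_u^1$ are given by the product in \eqref{S}. Parallel transport in the Hopf bundle from $u\cdot x-c$ to $u\cdot x$ identifies $N^1$ equivariantly with the model $N$. The two triples then satisfy the estimate of Definition~\ref{def} with $\tau=2$, and $\log\xi_C^1=\log\xi_C+O(1/R)$. The wave operators can therefore be computed with $\xi_C^1$ in place of $\xi_C$.

If $M$ is asymptotic to $N^1$ up to $O(R^{-\infty})$, then the errors in the first formula of \eqref{H}, and hence in \eqref{sigma}, become $O(R^{-\infty})$. Thus $F_u/F_u^1=1+O(|a|^{-\infty})$, and these rational functions coincide.
\end{proof}

\begin{Remark}\label{translate}
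Take $N^1$ to be the translate of $N$ by a $W$-invariant vector. The first part of the last proof shows that we can change $\iota$ so as to translate the arrangement of $M$ by any such vector.
\end{Remark}

\section{Monopoles and deformed instanton moduli spaces}

We use the following result, from \cite{B1} and \cite[Theorems 9.1 and 9.2]{B2} for monopoles, and from \cite[Section~4]{BBC} for bow varieties. In the region of well-separated constituents, the hyperk\"ahler structure of each of the spaces below differs by $O(e^{-\epsilon R})$, with derivatives, from the Gibbons--Hawking structure of the stated arrangement, divided by $W$. By Theorem~\ref{main}$(iii)$, these spaces are QALF manifolds with those arrangements.

In all cases $\Lambda$ has an orthogonal basis $e_{ij}$, where $i$ is the type of a constituent and the lengths are fixed by the masses. The group $W$ permutes the constituents of each type. The mirrors have $u=e_{ij}-e_{il}$, for which $u/|u|^2\notin\Lambda^*$. The weight $-4$ is therefore excluded.

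\subsection{Monopoles}

Consider framed ${\rm SU}(r+1)$-monopoles with maximal symmetry breaking, with the metric given by Nahm's equations. For $r=1$ this is the usual $L^2$-metric. The arrangement has weight $-2$ on the flats $x_{ij}=x_{il}$, and weight $1$ on the flats $x_{ij}=x_{i+1,l}$, $1\leq i<r$.

\begin{Corollary}
Every QALF manifold with this model is isomorphic to the monopole moduli space. In particular, for every $k\geq2$, the moduli space of ${\rm SU}(2)$-monopoles of charge $k$ is the only complete hyperk\"ahler manifold which is asymptotic to the Gibbons--Manton metric in the sense of Definition~\ref{def}.
\end{Corollary}

\begin{proof}
The weights parallel to a mirror add up to $-2$. By Theorem~\ref{main}$(ii)$, $m_{u,0}=-2$ and the others vanish. In each remaining direction there is a single flat $x_{ij}-x_{i+1,l}=c_i$, and $c_i$ depends only on $i$, by $W$-invariance. By Remark~\ref{translate} we can make all $c_i$ zero. Now apply Theorem~\ref{main}$(i)$.
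\end{proof}

\subsection{Deformed instanton moduli spaces}

Let $\sM_c$ be the bow variety of \cite{BBC}, of rank $k$, with $r$ $\lambda$-points, fixed positive lengths of the intervals, and noncommutativity parameter $c=c_R-c_L\in\oR^3\setminus\{0\}$. It is a complete manifold, and it has $k$ constituents of each type $i\in\oZ/r$. Its arrangement has weight $-2$ on the flats $x_{ij}=x_{il}$, and weight $1$ on the flats
\begin{equation}\label{bow}
x_{0j}=0,\qquad x_{ij}-x_{i+1,l}=c_i\quad(i\in\oZ/r),\qquad\text{where }\sum_ic_i=c.
\end{equation}
For $r=1$ we take $j\neq l$ here. Up to translation, the arrangement depends only on $c$. The model does not depend on $c$ at all, since the lifts of $W$ are classified by the finite group $H^1(W,T)$ and vary continuously with $c$.

\begin{Corollary}
The bow variety $\sM_c$ is the only complete hyperk\"ahler manifold which is asymptotic, up to $O(R^{-\infty})$, to the Lee--Weinberg--Yi structure found in \cite{BBC}. More generally, let $M$ be any QALF manifold with the same model. Then a translate of its arrangement has the above form for some $c\in\oR^3$, with the weights of coinciding flats added. If $c\neq0$, then $M\simeq\sM_c$.
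\end{Corollary}

\begin{proof}
The first statement follows from parts $(i)$ and $(iii)$ of Theorem~\ref{main}. For the second we use part $(ii)$ and $W$-invariance. There is one flat in each direction $e_{0j}$, and we translate these flats to $x_{0j}=0$. Let $r\geq2$. Then the weights parallel to a mirror add up to $-2$, so they are concentrated on the mirror. In each direction $e_{ij}-e_{i+1,l}$ there is one flat if $r\geq3$, and there are two, counted with multiplicity, if $r=2$. This gives \eqref{bow}.

If $r=1$, the weights parallel to a mirror add up to zero. Either they all vanish, which is the case $c=0$, or $m_{u,0}=-2$ and there are two further flats $u\cdot x=\pm c$. In all cases Theorem~\ref{main}$(i)$ completes the proof.
\end{proof}

\begin{Remark}
For $c=0$ the bow variety is singular, unless $k=r=1$. Theorem~\ref{main} shows that at most one smooth QALF manifold has this arrangement. We expect that there is none when $kr>1$, but we have not proved this. Note also that \eqref{vol} gives the volume growth of order $3kr$ stated in \cite[Section~4]{BBC}.
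\end{Remark}

\end{document}
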